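\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{principle}{The Gap Principle}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\coNP}{\mathbf{coNP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DENSE}{\textup{\textsc{Dense}}}
\newcommand{\GapSVP}{\mathrm{GapSVP}}
\newcommand{\dmin}{\delta_{\min}}
\newcommand{\dmax}{\delta_{\max}}
\DeclareMathOperator{\rk}{rk}

\title{Ring-LWE and the Hardness of $\NP\cap\coNP$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximating the shortest vector of an $n$-dimensional lattice within a factor $O(\sqrt n)$ is in $\NP\cap\coNP$ \cite{AR05}, but only as a promise problem, and hardness of such a problem is not known to imply $\PP\ne\NP\cap\coNP$. We remove the promise for module lattices. We give a \emph{language} in $\NP\cap\coNP$ that solves the approximation problem, with factor $r^{O(r)}\sqrt n$, on all modules of rank $r$ over power-of-two cyclotomic rings. For constant rank this matches the factor of Aharonov and Regev.

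It follows that each of the Ring-LWE, constant-rank Module-LWE and NTRU assumptions, with a suitable polynomial modulus, implies that $\NP\cap\coNP$ contains a language that is hard on average. Polynomial hardness suffices, and no oracle, advice or derandomization hypothesis is used. The case of unstructured LWE is not settled here.
\end{abstract}

\section{Introduction}

A language is in $\NP\cap\coNP$ if every string has a short certificate for the correct answer and none for the wrong answer. This class is believed to be larger than $\PP$, but few standard assumptions are known to imply that it is. One-way permutations do \cite{Bra79}. So does the hardness of factoring or of discrete logarithms, although both problems are easy for quantum algorithms \cite{Sho97}. In contrast, injective one-way functions do not yield a hard language in the class by black-box constructions, even together with indistinguishability obfuscation \cite{BDV21}. Ghosal et al.\ \cite{GIK23} obtained such a language relative to a random oracle, assuming $\mathbf{UP}\not\subseteq\mathbf{RP}$.

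Lattices are a natural further source of hard languages. Write $\lambda_1(L)$ for the length of a shortest nonzero vector of an $n$-dimensional lattice $L$. In $\GapSVP_\gamma$ one is given $L$ and $\theta>0$, and must tell \emph{yes-instances}, where $\lambda_1(L)\le\theta$, from \emph{no-instances}, where $\lambda_1(L)>\gamma\theta$. Short certificates for no-instances were found by Lagarias, Lenstra and Schnorr \cite{LLS90} for polynomial $\gamma$, by Banaszczyk \cite{Ban93} for $\gamma=n$, and by Aharonov and Regev \cite{AR05} for $\gamma=O(\sqrt n)$.

These results guarantee nothing about the lattices between the two thresholds, and this matters. The promise version of $\NP\cap\coNP$ contains a problem that is $\NP$-hard under Turing reductions \cite{ESY84,Gol06}, which the class of languages cannot do unless $\NP=\coNP$. To infer $\PP\ne\NP\cap\coNP$ from the hardness of $\GapSVP_\gamma$ one wants a \emph{separating language}: a set in $\NP\cap\coNP$ that contains all yes-instances and excludes all no-instances. Such a set must draw an exact boundary through the gap and certify, for every lattice, on which side it lies.

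To our knowledge, no hard language in $\NP\cap\coNP$ has been obtained from Learning With Errors (LWE) \cite{Reg09}, from its ring and module versions \cite{LPR13,LS15}, or from NTRU \cite{HPS98}. We obtain one from each of these assumptions except the first.

\subsection{Results}

Let $d$ be a power of two, and put $R=\Z[x]/(x^d+1)$ and $K=\Q[x]/(x^d+1)$. By listing coefficients, we view an $R$-submodule of $R^r$ of rank $r$ as a lattice of dimension $n=dr$.

\begin{theorem}\label{thm:main}
There is a language $\DENSE\in\NP\cap\coNP$ such that for every power of two $d$, every $r\ge2$, every module $L\subseteq R^r$ of rank $r$ and every rational $\theta>0$,
\begin{align*}
\lambda_1(L)\le\theta&\ \Longrightarrow\ (L,\theta)\in\DENSE,\\
\lambda_1(L)>r^{7(r-1)/2}\sqrt n\,\theta&\ \Longrightarrow\ (L,\theta)\notin\DENSE .
\end{align*}
\end{theorem}

The factor is $O(\sqrt n)$ for constant rank, and it is polynomial up to rank $O(\log n/\log\log n)$. Certificates have polynomial length for all $d$ and $r$.

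The idea is as follows. Known certificates only approximate $\lambda_1$, but the determinant of a submodule can be computed exactly once the submodule is exhibited. The language $\DENSE$ asks whether $L$ has a submodule whose determinant is at most a threshold depending on its rank. The logarithm of the threshold is a strictly convex function of the rank. This forces a \emph{gap} at any submodule that is optimal relative to the thresholds: all its quotients are much denser than all submodules of the remaining part of $L$. We show that a submodule with such a gap occurs in \emph{every} flag of $L$ whose pieces are approximately semistable and ordered by density. Thus approximate information is enough to list all the candidates, and exact determinants then decide between them.

It remains to certify approximate semistability. Let $\delta(M)$ be the determinant of a module $M$, normalized by its dimension as a lattice. Let $\dmin(M)$ be the least value of $\delta$ on a nonzero submodule. The module is \emph{semistable} if $\dmin(M)=\delta(M)$. Short dual vectors certify semistability up to a factor $n$. By taking them in a tensor power of $M$ over $R$, we make the loss independent of $d$.

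\begin{theorem}\label{thm:witness}
There is a polynomial-time verifier that takes a nonzero module $M\subseteq K^r$, with $r\ge 2$, and a string $w$, and has the following properties. If $M$ is semistable, it accepts some $w$ of polynomial length. If it accepts some $w$, then $\dmin(M)\ge\delta(M)/r^3$.
\end{theorem}

We then turn to the average case. Let $R_q=R/qR$. For a matrix $C\in R_q^{m\times k}$ define the module
\[
\Lambda(C)=\{(y,z)\in R^k\times R^m:\ z\equiv Cy \pmod q\}.
\]
Ring-LWE, Module-LWE and NTRU each assert that a uniform $C$ is indistinguishable from a certain random $C$ for which $\Lambda(C)$ has a planted short vector.

\begin{theorem}\label{thm:average}
For all $k,m\ge1$ there is a constant $c$ such that the following holds for all $d$ and all integers $B\ge1$ and $q\ge c\sqrt d\,B^{2+k/m}$. Let $\mathcal D$ be a distribution on $R_q^{m\times k}$ under which $\lambda_1(\Lambda(C))\le B$ with probability at least $1-\nu$. Draw $C$ from $\mathcal D$ or from the uniform distribution, according to a fair coin. Any algorithm that decides whether $(\Lambda(C),B)\in\DENSE$ with success probability $\frac12+\varepsilon$ distinguishes $\mathcal D$ from uniform with advantage at least $2\varepsilon-\nu-2^{-dm}$.
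\end{theorem}

\begin{corollary}\label{cor:hard}
Suppose that the Ring-LWE assumption, the constant-rank Module-LWE assumption or the NTRU assumption holds for some parameters as in Theorem~\ref{thm:average}. Then $\NP\cap\coNP$ contains a language that no probabilistic polynomial-time algorithm decides with non-negligible advantage on a certain efficiently samplable distribution. In particular, $\PP\ne\NP\cap\coNP$. If the assumption holds against circuits, or against quantum algorithms, then $\NP\cap\coNP$ is not contained in $\PP/\mathrm{poly}$, or in $\mathbf{BQP}$, respectively.
\end{corollary}

For example, if secrets and errors have coefficients bounded by $\eta\ge1$, then a modulus of order $\eta^4d^{2.5}$ suffices for Ring-LWE, and one of order $\eta^3d^2$ suffices for NTRU.

\subsection{Consequences and relations to previous work}

Our results have a worst-case side and an average-case side.

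\medskip
\textbf{(i)} Theorem~\ref{thm:main} is unconditional. It shows that if $\PP=\NP\cap\coNP$, then $\GapSVP_{O(\sqrt n)}$ on modules of any constant rank is in $\PP$. The exponent $1/2$ is a natural limit: on general lattices, $\GapSVP$ with factor $n^{1/2-\varepsilon}$ is $\NP$-hard, by a recent result of Hair and Sahai (see \cite[Theorem~1.4]{HS26}).

\smallskip
\textbf{(ii)} Corollary~\ref{cor:hard} bases the average-case hardness of $\NP\cap\coNP$ on the asymptotic forms of the assumptions most used in lattice cryptography. For suitable Gaussian errors and polynomial moduli, Ring-LWE and Module-LWE follow in turn from the worst-case quantum hardness of finding short vectors in ideal and module lattices \cite{LPR13,LS15}.

\medskip
The module structure is used twice. There are only $r$ thresholds to space apart, rather than $n$, and the $t$th tensor power over $R$ has dimension $dr^t$, rather than $n^t$. For unstructured lattices, where $d=1$ and $r=n$, our factor is worse than that of the LLL algorithm \cite{LLL82}. So we prove nothing about plain LWE.

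The flags we use are approximate versions of the canonical filtration of Stuhler \cite{Stu76} and Grayson \cite{Gra84}, which has been applied to lattice problems in \cite{RS17,Dad19}. Flags of submodules also underlie reduction algorithms for module lattices \cite{MS20}. Rank-two modules that are promised to have an unusually dense submodule, and their relation to NTRU, were studied by Felderhoff, Pellet-Mary and Stehl\'e \cite{FPS22}. Amplifying a lattice gap by tensor powers is a known technique \cite{HR12,HS26}. Our use of it rests on a theorem of Chen \cite{Che09}.

\paragraph{Comparison with Hunkenschr\"oder \cite{Hun19} and Ghosal et al.\ \cite{GIK23}.}
A lattice problem without a promise is already known to be in $\NP\cap\coNP$: Hunkenschr\"oder proved this for deciding whether a lattice is a rotation of $\Z^n$ (see \cite{BF26} for related results on self-dual lattices). The hardness of that problem is a separate assumption, which is not known to follow from LWE or its variants. Ghosal et al.\ turn a hard promise problem into a hard language by using a non-interactive zero-knowledge proof, which they obtain from the random oracle. Our instances carry no proof. The language is defined on all module lattices, and the certificate handles those that violate the promise.

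\section{Preliminaries}

\subsection{Modules and determinants}

The ring $R$ is the ring of integers of the number field $K$. We identify $K^a$ with $\Q^{ad}$, with its usual inner product and Euclidean norm. A \emph{subspace} always means a $K$-subspace. Multiplication by $x$ is a signed permutation of the coordinates, hence an orthogonal map. So the orthogonal complement $V^\perp$ of a subspace $V$ is a subspace, and the orthogonal projection $\pi_V$ onto $V^\perp$ is $K$-linear.

A \emph{module} is a finitely generated $R$-submodule $M$ of some $K^a$. Its \emph{rank} $\rk M$ is the dimension over $K$ of its span $KM$. It is a lattice of dimension $d\rk M$, and $\det M$ denotes the covolume of this lattice in its real span, with $\det 0=1$. For $M\neq0$ put
\[
\delta(M)=(\det M)^{1/(d\rk M)} .
\]
The dual $M^*=\{y\in KM:\langle y,M\rangle\subseteq\Z\}$ is a module with $\det M^*=1/\det M$. For a subspace $V\subseteq KM$ we write $M/V$ for the module $\pi_V(M)$. As for all lattices,
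\begin{equation}\label{eq:mult}
\det M=\det(M\cap V)\cdot\det(M/V),\qquad (M/V)^*=M^*\cap V^\perp .
\end{equation}
For $M\ne0$ define
\[
\dmin(M)=\min_{0\ne V\subseteq KM}\delta(M\cap V),\qquad
\dmax(M)=\max_{V\subsetneq KM}\delta(M/V).
\]
Both extrema are attained, since a lattice has finitely many sublattices with determinant below a given bound. A submodule $N\subseteq M$ has finite index in $M\cap KN$, so $\dmin(M)$ is also the minimum of $\delta$ over all nonzero submodules.

\begin{lemma}\label{lem:basic}
Let $M$ and $M'$ be nonzero modules.
\begin{enumerate}
\item[(a)] $\dmax(M)=1/\dmin(M^*)$. If $M$ is semistable, then so is $M^*$.
\item[(b)] $\delta(Rv)\le\|v\|$ for every $v\ne0$, and $\dmin(M)\le\lambda_1(M)\le\sqrt{d\rk M}\;\delta(M)$.
\item[(c)] If $0\neq\pi_U(M)\subseteq M'$ for some subspace $U$, then $\dmin(M')\le\dmax(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim follows from the second identity in \eqref{eq:mult}. For $0\ne V\subsetneq KM$, the first identity shows that $\delta(M)$ is a weighted geometric mean of $\delta(M\cap V)$ and $\delta(M/V)$. If $M$ is semistable, this gives $\delta(M/V)\le\delta(M)$. Hence $\dmax(M)=\delta(M)$, that is, $\dmin(M^*)=\delta(M^*)$.

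(b) The lattice $Rv$ has the basis $v,xv,\dots,x^{d-1}v$, whose vectors all have length $\|v\|$. Hadamard's inequality gives $\delta(Rv)\le\|v\|$, and hence $\dmin(M)\le\lambda_1(M)$. The last inequality is Minkowski's theorem.

(c) Let $V=U\cap KM$. Then $\pi_U(M)=\pi_U(M/V)$. On the span of $M/V$ the map $\pi_U$ is injective and does not increase lengths, so it does not increase volumes. Therefore $\dmin(M')\le\delta(\pi_U(M))\le\delta(M/V)\le\dmax(M)$.
\end{proof}

We use Banaszczyk's transference theorem \cite{Ban93} in the following form: the dual of a $D$-dimensional lattice $\Lambda$ contains $D$ linearly independent vectors of length at most $D/\lambda_1(\Lambda)$.

Modules are presented by rational $\Z$-bases. Bases of $M\cap V$, $M/V$ and $M^*$, and the rational number $(\det M)^2$, are computable in polynomial time by linear algebra and the Hermite normal form \cite{KB79}.

\subsection{Tensor products}

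For $u\in K^a$ and $v\in K^b$, let $u\otimes v\in K^{ab}$ have the coordinates $u_iv_j$, where the products are taken in $K$. Let $M\otimes M'$ be the $\Z$-span of all $u\otimes v$ with $u\in M$ and $v\in M'$. It is a module of rank $\rk M\cdot\rk M'$.

\begin{proposition}[Chen \cite{Che09}]\label{prop:chen}
For every nonzero module $M$ and every $t\ge1$,
\[
\delta(M^{\otimes t})=\delta(M)^t
\qquad\text{and}\qquad
\dmin(M^{\otimes t})\ge\left(\frac{\dmin(M)}{\rk M}\right)^{t}.
\]
\end{proposition}

Chen states this in the language of Hermitian vector bundles, and we spell out the translation. For each of the $d$ embeddings $\sigma:K\to\mathbb C$, give $M$ the metric induced by the standard Hermitian form on $\mathbb C^a$. Let $v_1,\dots,v_k\in M$ be a $K$-basis of $KM$, let $N=\sum_iRv_i$, and let $H_\sigma=(\langle\sigma v_i,\sigma v_j\rangle)_{i,j}$. The \emph{slope} of $M$ is defined as
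\[
\widehat\mu(M)=\frac1{dk}\Big(\log[M:N]-\frac12\sum_\sigma\log\det H_\sigma\Big),
\]
and $\widehat\mu_{\max}(M)$ is the largest slope of a nonzero submodule. Slopes add under tensor products \cite[Section~2]{Che09}. Theorem~1.1 of \cite{Che09} states that, over the integers of any number field,
\[
\widehat\mu_{\max}(E_1\otimes\dots\otimes E_t)\le\sum_{i=1}^t\big(\widehat\mu_{\max}(E_i)+\log\rk E_i\big).
\]
Our tensor product is the tensor product of bundles, because modules over the Dedekind domain $R$ that are finitely generated and torsion-free are projective.

It remains to see that $\widehat\mu=-\log\delta$. The $d\times d$ matrix $F=(\sigma(x)^e/\sqrt d)_{0\le e<d,\,\sigma}$ is unitary, so $\langle u,v\rangle=\frac1d\sum_\sigma\langle\sigma u,\sigma v\rangle$. The Gram matrix of the $\Z$-basis $(x^ev_i)$ of $N$ is therefore $(F\otimes I)\,\mathrm{diag}(H_\sigma)\,(F\otimes I)^*$. Hence $(\det N)^2=\prod_\sigma\det H_\sigma$, and $\det M=\det N/[M:N]$ gives the claim.

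\section{The gap principle}\label{sec:principle}

Fix a module $L\subseteq R^r$ of rank $r\ge2$ and a rational $\theta>0$. Define the \emph{thresholds}
\[
\tau_j=\theta\,r^{7(j-1)}\qquad(j=1,2,\dots),
\]
and the \emph{potential} of a subspace $V\subseteq K^r$ of dimension $j$,
\[
\Phi(V)=\frac{\det(L\cap V)}{(\tau_1\tau_2\cdots\tau_j)^d}.
\]
Thus $\Phi(0)=1$. Since $\det(L\cap V)^2$ is a positive integer, $\Phi$ attains its minimum. We call a subspace \emph{optimal} if it minimizes $\Phi$ among all subspaces of $K^r$, including $0$.

\begin{definition}[Balanced flag]\label{def:flag}
The \emph{pieces} of a chain of subspaces $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_h=K^r$ are the modules $G_i=(L\cap V_i)/V_{i-1}$. The chain is a \emph{balanced flag} if $\delta(G_1)\le\dots\le\delta(G_h)$ and, for all $i$,
\[
\dmin(G_i)\ge\delta(G_i)/r^3\qquad\text{and}\qquad\dmax(G_i)\le r^3\,\delta(G_i).
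\]
\end{definition}

A module may have many balanced flags. The following statement is what lets any one of them answer an exact question.

\begin{principle}
Every optimal subspace is a member of every balanced flag.
\end{principle}

We first show that an optimal subspace splits $L$ into a dense part and a sparse part.

\begin{proposition}\label{prop:gap}
Let $W$ be an optimal subspace of dimension $j$. If $j>0$ then $\dmax(L\cap W)\le\tau_j$. If $j<r$ then $\dmin(L/W)\ge\tau_{j+1}$.
\end{proposition}

\begin{proof}
Let $U\subsetneq W$ have dimension $i$. By \eqref{eq:mult} and $\Phi(W)\le\Phi(U)$,
\[
\det\big((L\cap W)/U\big)=\frac{\det(L\cap W)}{\det(L\cap U)}\le(\tau_{i+1}\cdots\tau_j)^d\le\tau_j^{\,d(j-i)} .
\]
This is the first claim. For the second, let $U'\subseteq W^\perp$ be a nonzero subspace, and let $U=W+U'$ have dimension $i$. Then $(L/W)\cap U'=(L\cap U)/W$, and
\[
\det\big((L\cap U)/W\big)=\frac{\det(L\cap U)}{\det(L\cap W)}\ge(\tau_{j+1}\cdots\tau_i)^d\ge\tau_{j+1}^{\,d(i-j)} .\qedhere
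\]
\end{proof}

\begin{proof}[Proof of the Gap Principle]
Let $W$ be optimal of dimension $j$, and let $V_0,\dots,V_h$ be a balanced flag. Since the $\delta(G_i)$ are nondecreasing, there is a $p\in\{0,\dots,h\}$ such that
\[
r^3\,\delta(G_i)<\tau_{j+1}\iff i\le p .
\]
We prove that $W=V_p$.

Suppose that $V_p\not\subseteq W$. Then $j<r$. Let $i$ be least with $V_i\not\subseteq W$, so that $1\le i\le p$. As $V_{i-1}\subseteq W$, we have $\pi_W(G_i)=\pi_W(L\cap V_i)$, which is a nonzero submodule of $L/W$. Proposition~\ref{prop:gap} and Lemma~\ref{lem:basic}(c) give the contradiction
\[
\tau_{j+1}\le\dmin(L/W)\le\dmax(G_i)\le r^3\,\delta(G_i)<\tau_{j+1}.
\]

Suppose that $W\not\subseteq V_p$. Then $j>0$. Let $i$ be least with $W\subseteq V_i$, so that $i>p$. The projection $\pi_{V_{i-1}}$ maps $L\cap W$ onto a nonzero submodule of $G_i$. The same two statements give
\[
\frac{\tau_{j+1}}{r^6}\le\frac{\delta(G_i)}{r^3}\le\dmin(G_i)\le\dmax(L\cap W)\le\tau_j=\frac{\tau_{j+1}}{r^7},
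\]
which is impossible since $r\ge2$.
\end{proof}

\section{From short witnesses to a separating language}

In this section we derive Theorem~\ref{thm:main} from Theorem~\ref{thm:witness}, which is proved in Section~\ref{sec:witness}.

\subsection{The language}

An \emph{instance} consists of a power of two $d$, an integer $r\ge2$, a basis of an $n$-dimensional lattice $L\subseteq\Z^n=R^r$ that is closed under multiplication by $x$, and a rational $\theta>0$. Instances can be recognized in polynomial time, so all other strings can be rejected outright.

\begin{definition}
$\DENSE$ is the set of instances for which $\Phi(V)\le1$ for some nonzero subspace $V$.
\end{definition}

\begin{lemma}\label{lem:separates}
If $\lambda_1(L)\le\theta$, then $(L,\theta)\in\DENSE$. If $(L,\theta)\in\DENSE$, then $\lambda_1(L)\le r^{7(r-1)/2}\sqrt n\,\theta$.
\end{lemma}

\begin{proof}
If $0\ne v\in L$ and $\|v\|\le\theta$, then $\det(L\cap Kv)\le\det(Rv)\le\theta^d$ by Lemma~\ref{lem:basic}(b). So $\Phi(Kv)\le1$. Conversely, if $\Phi(V)\le1$ and $V$ has dimension $j\ge1$, then
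\[
\delta(L\cap V)\le(\tau_1\cdots\tau_j)^{1/j}=\theta\,r^{7(j-1)/2}.
\]
Now apply Lemma~\ref{lem:basic}(b) to $L\cap V$.
\end{proof}

\subsection{The certificate}

The same certificate will serve for both answers. It is built on the canonical filtration \cite{Stu76,Gra84}. We include the short construction because we need a bound on its size.

\begin{lemma}\label{lem:exists}
There is a chain $0=V_0\subsetneq\dots\subsetneq V_h=K^r$ whose pieces are semistable and satisfy $\delta(G_1)\le\dots\le\delta(G_h)$, and in which each $V_i$ is spanned over $\Q$ by integer vectors of length at most $n^{n/2}\det L$.
\end{lemma}

\begin{proof}
Given $V_{i-1}\ne K^r$, choose a nonzero subspace $U\subseteq V_{i-1}^\perp$ that attains $\dmin(L/V_{i-1})$, and put $V_i=V_{i-1}+U$. Then $G_i=(L/V_{i-1})\cap U$ is semistable. For $i<h$, the module $(L\cap V_{i+1})/V_{i-1}$ is a submodule of $L/V_{i-1}$, so its value of $\delta$ is at least $\delta(G_i)$. By \eqref{eq:mult} this value is a weighted geometric mean of $\delta(G_i)$ and $\delta(G_{i+1})$. Hence $\delta(G_{i+1})\ge\delta(G_i)$.

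Similarly, $\delta(L\cap V_i)$ is the geometric mean of $\delta(G_1),\dots,\delta(G_i)$, weighted by rank. So $\delta(L\cap V_i)\le\delta(L)$. Since $\delta(L)\ge1$, this gives $\det(L\cap V_i)\le\det L$. By Minkowski's second theorem, the product of the successive minima of $L\cap V_i$ is at most $n^{n/2}\det L$. Each of them is at least $1$, so each is at most this bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:separates} it suffices to show that $\DENSE\in\NP\cap\coNP$. A \emph{certificate} consists of $\Q$-bases of $V_1,\dots,V_h$ and two strings $w_i,w_i'$ for each $i$. The verifier does the following.
\begin{enumerate}
\item It checks that the $V_i$ are closed under multiplication by $x$ and form a strictly increasing chain from $V_0=0$ to $V_h=K^r$. It computes the pieces $G_i$ and their duals.
\item It checks that $\delta(G_1)\le\dots\le\delta(G_h)$.
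\item It checks that the verifier of Theorem~\ref{thm:witness} accepts $(G_i,w_i)$ and $(G_i^*,w_i')$ for all $i$.
\item If some check fails, it gives no answer. Otherwise it answers ``yes'' if $\Phi(V_i)\le1$ for some $i\ge1$, and ``no'' if not.
\end{enumerate}
The comparisons in steps 2 and 4 become comparisons of rational numbers after raising both sides to a power that is at most $2n^2$. So they are done exactly, and the verifier runs in polynomial time. Two facts complete the proof.

\smallskip\noindent
\textbf{(i)} \emph{Every instance has a certificate of polynomial length that passes the checks.} Take the chain of Lemma~\ref{lem:exists}. Its pieces have bases of polynomial size. They are semistable, and so are their duals, by Lemma~\ref{lem:basic}(a). Theorem~\ref{thm:witness} supplies the strings $w_i$ and $w_i'$.

\smallskip\noindent
\textbf{(ii)} \emph{Every answer is correct.} This is clear for ``yes''. Suppose that the checks pass and the instance is in $\DENSE$. Theorem~\ref{thm:witness} gives $\dmin(G_i)\ge\delta(G_i)/r^3$. Together with Lemma~\ref{lem:basic}(a), it also gives
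\[
\dmax(G_i)=1/\dmin(G_i^*)\le r^3/\delta(G_i^*)=r^3\,\delta(G_i).
\]
So the chain is a balanced flag. Some nonzero subspace has potential at most $1=\Phi(0)$, so some nonzero subspace $W$ is optimal, and $\Phi(W)\le1$. By the Gap Principle, $W=V_i$ for some $i\ge1$. Hence the verifier answers ``yes''.
\end{proof}

\section{Short witnesses for semistable modules}\label{sec:witness}

We now prove Theorem~\ref{thm:witness}. Let $M\subseteq K^r$ have rank $k\ge1$, and let $t$ be the least positive integer with $r^t\ge d$. Then $r^t\le rd$ and $t\le1+\log_2d$. So $M^{\otimes t}$ is a lattice of dimension $dk^t$ in a space of dimension $dr^t\le n^2$.

\begin{definition}
A \emph{witness} for $M$ is a list of $dk^t$ linearly independent vectors of $(M^{\otimes t})^*$, each of length at most
\[
\beta=\big(r^3/\delta(M)\big)^t .
\]
\end{definition}

The verifier accepts exactly the witnesses.

\paragraph{Step 1: a semistable module has a witness.}
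If $M$ is semistable, Lemma~\ref{lem:basic}(b) and Proposition~\ref{prop:chen} give
\[
\lambda_1(M^{\otimes t})\ge\dmin(M^{\otimes t})\ge\big(\delta(M)/k\big)^t .
\]
By the transference theorem, $(M^{\otimes t})^*$ contains $dk^t$ linearly independent vectors of length at most
\[
dk^t\cdot\big(k/\delta(M)\big)^t\le r^{3t}/\delta(M)^t=\beta .
\]
Here we used $d\le r^t$ and $k\le r$.

\paragraph{Step 2: a witness excludes dense submodules.}
Suppose that $M$ has a witness. Let $N\subseteq M$ be a nonzero submodule, and put $P=N^{\otimes t}\subseteq M^{\otimes t}$. Project the vectors of the witness orthogonally onto the span of $P$. The projections have integer inner products with $P$, so they lie in $P^*$. They have length at most $\beta$. They also span the span of $P$, because the witness spans the span of $M^{\otimes t}$.

A maximal independent set of projections therefore generates a sublattice of finite index in $P^*$. Hadamard's inequality gives $\delta(P^*)\le\beta$. By Proposition~\ref{prop:chen}, $\delta(P^*)=\delta(N)^{-t}$. Taking $t$th roots, we get $\delta(N)\ge\delta(M)/r^3$.

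\paragraph{Step 3: witnesses are short and can be checked in polynomial time.}
We first compute a basis of $M^{\otimes t}$. After clearing a common denominator, we may assume for this purpose that $M\subseteq R^r$. Let $S$ bound the $\ell_1$-norms of its basis vectors. Since $\|u\otimes v\|_1\le\|u\|_1\|v\|_1$, for each $e\le t$ the integer lattice $M^{\otimes e}$ is generated by vectors of length at most $S^e$. It then has a basis of vectors of length at most $n^2S^e$, so its Hermite normal form has size polynomial in $n$ and $\log S$.

The products of a basis of $M^{\otimes e}$ with a basis of $M$ generate $M^{\otimes(e+1)}$, and there are at most $n^3$ of them. So we can compute the Hermite normal forms for $e=1,\dots,t$ one after another, in polynomial time overall. From the last one we obtain a basis of $(M^{\otimes t})^*$.

Membership in this lattice and linear independence are checked by linear algebra. The condition $\|w\|\le\beta$ is equivalent to
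\[
(\|w\|^2)^{dk}\,(\det M)^{2t}\le r^{6tdk},
\]
which compares rational numbers of polynomial size. Finally, the vectors of $(M^{\otimes t})^*$ have a common denominator of polynomial bit length, and $\log\beta$ is polynomially bounded. So every witness has polynomial length. This proves Theorem~\ref{thm:witness}.\qed

\begin{remark}
Proposition~\ref{prop:chen} is needed only for the size of the approximation factor. If we take $t=1$, replace $r^3$ by $n$ and replace $r^7$ by $n^3$, the same proofs give Theorem~\ref{thm:main} with factor $n^{O(r)}$, using only the inequalities of Hadamard, Minkowski and Banaszczyk. This already yields Corollary~\ref{cor:hard} with a larger polynomial modulus.
\end{remark}

\section{Reduction from Ring-LWE, Module-LWE and NTRU}

In this section $r=k+m$ and $n=dr$. For $C\in R_q^{m\times k}$, the module $\Lambda(C)\subseteq R^r$ contains $qR^r$, so it has rank $r$. A basis is computable from $C$ in polynomial time. We use a standard counting argument to show that a uniform $C$ gives a no-instance. It needs no assumption on how $q$ factors in $R$.

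\begin{lemma}\label{lem:uniform}
Let $\rho\ge\sqrt n$ and $q\ge2\rho\,(7\rho/\sqrt n)^{r/m}$. If $C\in R_q^{m\times k}$ is uniform, then $\lambda_1(\Lambda(C))\le\rho$ with probability at most $2^{-dm}$.
\end{lemma}

\begin{proof}
Fix a nonzero $(y,z)\in R^k\times R^m$ of length at most $\rho$. If $y=0$, then $(y,z)\notin\Lambda(C)$, because $q>\rho$. Otherwise let $v\in R$ be a nonzero coordinate of $y$, and fix all columns of $C$ except the one that multiplies $v$. The $m$ entries of $Cy$ are then independent, and each is uniform on a coset of $vR_q$. By Lemma~\ref{lem:basic}(b),
\[
|vR_q|=\frac{q^d}{[R:vR+qR]}\ge\frac{q^d}{\det(Rv)}\ge(q/\rho)^d .
\]
So $(y,z)\in\Lambda(C)$ with probability at most $(\rho/q)^{dm}$.

The number of integer points of length at most $\rho$ is at most the volume of the ball of radius $\rho+\sqrt n/2\le3\rho/2$. The unit ball has volume at most $(2\pi e/n)^{n/2}$, so this number is at most $(7\rho/\sqrt n)^{n}$. The union bound gives a probability of at most
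\[
\Big((7\rho/\sqrt n)^{r/m}\,\rho/q\Big)^{dm}\le2^{-dm}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Put $\kappa=r^{7(r-1)/2}$, $\rho=\kappa\sqrt n\,B$ and $c=2\kappa\sqrt r\,(7\kappa)^{r/m}$. The condition $q\ge c\sqrt d\,B^{2+k/m}$ is then exactly the hypothesis of Lemma~\ref{lem:uniform}. By Theorem~\ref{thm:main}, the instance $(\Lambda(C),B)$ is in $\DENSE$ with probability at least $1-\nu$ when $C$ is drawn from $\mathcal D$, and with probability at most $2^{-dm}$ when $C$ is uniform. Let $p_1$ and $p_0$ be the probabilities that the algorithm accepts in these two cases. Then
\[
\tfrac12+\varepsilon\le\tfrac12(p_1+\nu)+\tfrac12(1-p_0+2^{-dm}),
\]
so $p_1-p_0\ge2\varepsilon-\nu-2^{-dm}$.
\end{proof}

We now state the assumptions. The security parameter is $d$, and the integers $q$ and $B$ are computable in time polynomial in $d$. Secrets are drawn from an efficiently samplable distribution. Each assumption says that no efficient algorithm distinguishes the matrix $C$ below from a uniform one with non-negligible advantage.
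\begin{itemize}
\item \emph{Module-LWE} of constant rank $\ell$, with a constant number $m$ of samples, in the usual normal form with short secrets \cite{ACPS09,LS15}. Here $C=[A\mid As+e]$, where $A\in R_q^{m\times\ell}$ is uniform, $s\in R^\ell$ and $e\in R^m$. The vector $(s,1,e)$ has length at most $B$ except with negligible probability. Thus $k=\ell+1$.
\item \emph{Ring-LWE} \cite{LPR13}. This is the case $\ell=1$. One sample is enough for us, and then $k=2$ and $m=1$.
\item \emph{NTRU} \cite{HPS98}, in its decision form. Here $C=g/f\in R_q$, where $f,g\in R$ and $f$ is invertible modulo $q$. The vector $(f,g)$ has length at most $B$ except with negligible probability. Thus $k=m=1$.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
For Module-LWE and Ring-LWE, the module $\Lambda(C)$ contains the nonzero vector with $y=(s,-1)$ and $z=-e$. For NTRU it contains $(f,g)$. So Theorem~\ref{thm:average} applies with negligible $\nu$, and its distribution on instances is efficiently samplable. An algorithm that decides $\DENSE$ on this distribution with non-negligible advantage would break the assumption. The reduction makes a single call to the algorithm, so it applies equally to randomized algorithms, circuits and quantum algorithms. By Theorem~\ref{thm:main}, $\DENSE\in\NP\cap\coNP$.
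\end{proof}

\end{document}
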